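# Root-n Estimation of Causal Effects of Continuous Treatments using Three-Valued Instruments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under rank restrictions, a discrete instrument can identify the dose-response function of a continuous treatment. The known arguments pass through infinitely many comparisons and do not say how accurately the function can be estimated. We show that three instrument values can deliver the same convergence rates as random assignment of the treatment itself, for any number of treatments. Under a condition on the observed treatment distributions, one estimator recovers all bin averages of the mean or quantile dose-response function at the root-n rate, and the function itself at the optimal regression rate. Both equations are nonparametric, and weighted average effects have asymptotically normal estimators. With a scalar treatment the condition holds, for example, for three normal arms whose (mean, standard deviation) pairs are not collinear. Two instrument values never give root-n bin contrasts in this model, and neither do three values that only shift the location of a transformed treatment.

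**JEL codes**: C14, C21, C26

**Keywords**: Continuous treatment, Discrete instrument, Non-separable model, Rank similarity, Dose-response function, Regular identification

## 1 Introduction

Researchers can seldom assign a continuous treatment such as sleep, income or exposure to pollution. They assign one of a few encouragements instead. Bessone et al. (2021), for example, use three arms to move night sleep. Let $Y$ be the outcome, $T$ the treatment, $Z$ the instrumental variable (IV), and $q_z(u)$ the $u$ quantile of $T$ in arm $z$. Dong and Lee (2023) show that, under treatment rank similarity,

$$\tau_z(u):=\frac{\mathbb E[Y|Z=z,T=q_z(u)]-\mathbb E[Y|Z=0,T=q_0(u)]}{q_z(u)-q_0(u)}\tag{1}$$

is an average causal effect at treatment rank $u$. They aggregate these effects into doubly robust estimands.

The limitation of (1) is that the instrument decides which doses are compared. A policy maker usually has other doses in mind and needs the dose-response function. Dong and Lee name this function as the ideal target, and note that a restriction on the outcome is needed to identify it. Torgovitsky (2015) and D'Haultfœuille and Février (2015) show that outcome rank invariance is enough. They link two doses by a sequence of comparisons at equal rank and pass to a limit. Every link adds sampling error, so this identification could be of little use in estimation.

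This paper shows that with three arms the errors need not accumulate. A comparison at equal rank carries an interval of doses to another interval. If a chain of comparisons can stretch every short interval and then bring it back to a fixed region, each repetition of the chain uses more observations than the last. The errors then form a geometric series. We call such a first stage *amplifying*. This is a property of the observed distribution of $(T,Z)$.

We obtain three sets of results. 1) An amplifying first stage makes the model well posed: the error in the dose-response function is at most a constant times the error in the observable moments, in the same norm (Theorems 1 and 2). Three arms are amplifying under explicit conditions for a treatment vector of any dimension (Proposition 1). 2) With the first stage unknown, bin averages, weighted average derivatives and effects of changing the dose distribution are estimable at the root-n rate, with normal limits. The function itself is estimable at the rate of exogenous regression (Theorems 3 and 4). 3) Root-n estimation of bin contrasts is impossible with two arms, and with three arms in a transformation model $\Lambda(T)=a_Z+V$ (Theorem 5). For scalar location-scale first stages, and for nondegenerate analytic ones, the transformation model is the only obstruction with three arms (Theorem 6).

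Our approach draws on two strands of literature. The first is the control variable literature (Newey, Powell and Vella, 1999; Imbens and Newey, 2009). The group of comparisons used below is due to D'Haultfœuille and Février (2015). Identification with vector treatments is studied in the supplements to that paper and to Torgovitsky (2015), and by Gunsilius (2023). Torgovitsky (2017) gives root-n estimation when the outcome equation is parametric. Masten and Torgovitsky (2016), Newey and Stouli (2021) and Chernozhukov et al. (2024) accommodate discrete instruments by restricting the form of the response or of the selection. Sunada (2026) attains the exogenous rate in an additive model with a continuous instrument. Centorrino, Fève and Florens (2019) use a discrete instrument without a rank restriction, and their problem is ill posed. We know of no earlier root-n result for these functionals when the instrument is discrete and both response and selection are nonparametric.

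The second strand is smooth dynamics. An expansion argument going back to Sullivan shows that a minimal smooth group action on the circle is ergodic if every point can be expanded; see Deroin, Kleptsyn and Navas (2009) for the history. Theorem 1 is a quantitative and multivariate relative of that result. DeWitt and Dolgopyat (2025) prove related spectral gaps for volume-preserving maps. Our proof uses coupling of regular densities, as in Young (1999) and Chernov and Dolgopyat (2009). The use of commutators near a fixed point to obtain dense orbits follows Nakai (1994).

Section 2 treats mean effects, and Section 3 treats non-separable outcomes. Section 4 gives the estimators and their asymptotic theory. Section 5 gives the impossibility result and the dichotomy, and Section 6 concludes. Proofs are in the appendix.

## 2 Stable Identification in the Basic Setup

Let $Z\in\{0,\dots,K\}$, $T\in\mathcal T\subset\mathbb R^d$ and $Y\in\mathbb R$. The potential outcome $Y_t$ is a function of $t$ and of a disturbance $\varepsilon$ of arbitrary dimension. The potential treatment in arm $z$ is $q_z(U_z)$. We observe $T=q_Z(U)$ and $Y=Y_T$, where $U:=U_Z$.

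A *box* is a product of $d$ compact nondegenerate intervals, and $|R|$ is the volume of the box $R$. In the *open setup*, $\mathcal U=(0,1)^d$ and $\mathcal T$ is a product of open intervals, possibly unbounded. In the *closed setup*, $\mathcal U=[0,1]^d$ and $\mathcal T$ is a box. Open sets and neighborhoods are relative to $\mathcal U$ or $\mathcal T$.

**Assumption 1 (Treatment quantile representation).** *$q_z(u)=(q_{z1}(u_1),\dots,q_{zd}(u_d))$ is a $C^2$ diffeomorphism of $\mathcal U$ onto $\mathcal T$ with increasing components. $U_z$ has a density, and its marginals are uniform.*

**Assumption 2 (Independence and treatment rank similarity).** *For every $z$, $Z\perp(U_z,\varepsilon)$ and $U_z|\varepsilon\sim U_0|\varepsilon$.*

Given $Z=z$, the pair $(U,\varepsilon)$ has the law of $(U_z,\varepsilon)$, which does not depend on $z$. Hence $Z\perp(U,\varepsilon)$, and $q_{zj}$ is the observed quantile function of $T_j$ in arm $z$.

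**Assumption 3 (Mean separability).** *$\mathbb E[Y_t|U=u]=g(t)+\lambda(u)$, with $g$ continuous.*

Individual effects may vary freely under Assumption 3, but their mean does not depend on the treatment rank. Section 3 gives an alternative that permits sorting on gains. Here $g(t)-g(t')=\mathbb E[Y_t-Y_{t'}]$, and the numerator of (1) equals

$$g(q_z(u))-g(q_0(u)).\tag{2}$$

The task is to recover $g$ from (2), up to a constant.

The *matching map* $q_{z'}\circ q_z^{-1}$ sends a dose in arm $z$ to the dose of equal rank in arm $z'$. A *chain* is a finite composition of matching maps. Chains form a group, and each has the form $\gamma(t)=(\gamma_1(t_1),\dots,\gamma_d(t_d))$.

**Assumption 4 (Amplifying first stage).** *(i) There is a box $V_0\subset\mathcal T$ such that every $t\in\mathcal T$ has a chain $\gamma$ with $\gamma(t)\in V_0$ and $\gamma_j'(t_j)>2$ for all $j$. (ii) For any nonempty open sets $O,O'\subset\mathcal T$, some chain satisfies $\gamma(O)\cap O'\ne\emptyset$.*

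As an example, take the arms $N(0,1)$, $N(0,4)$ and $N(1,1)$. The matching maps include $t\mapsto2t$ and $t\mapsto t+1$. The first doubles an interval, and the second can return it to a neighborhood of zero. Neither map can do both jobs alone. The next result shows that this example is typical.

**Proposition 1.** *Let Assumption 1 hold in the open setup, with $K\ge2$. Let $a_{zj}$ and $b_{zj}>0$ be numbers such that, for each $j$, the three points $(a_{zj},b_{zj})$, $z=0,1,2$, are not collinear. Let the ratios $b_{1j}/b_{0j}$, $j=1,\dots,d$, be distinct and larger than one. Then Assumption 4 holds in each of the following cases.*

*(a) $\mathcal T=\mathbb R^d$, and $q_{zj}(u)=a_{zj}+b_{zj}v_j(u)$ for $z=0,1,2$ and some functions $v_j$.*

*(b) $\mathcal T=(0,1)^d$ and $q_{1j}<q_{0j}$ for all $j$. For $z=0,1,2$, the density $f_{zj}$ of $T_j$ in arm $z$ is $C^2$ on $[0,1)$, with $b_{zj}=f_{zj}(0)$ and $a_{zj}=f_{zj}'(0)/(2f_{zj}(0))$.*

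Case (b) involves no functional form. Suppose the densities are smooth and positive, and one arm lowers the quantiles of every treatment. Then the conditions can fail only if the boundary values satisfy one of finitely many nontrivial polynomial equations. An arm that raises the quantiles is handled by reflection. When $d=1$, the condition on the ratio follows from non-collinearity after relabeling the arms.

To measure errors, let $\omega(v)=\sqrt{v\log(e+1/v)}$. For a box $B$, define

$$\|h\|_B:=\sup_{\text{boxes }R\subset B}\frac{\left|\int_Rh\right|}{\omega(|R|)}.$$

This is a multiscale norm of the type used by Dümbgen and Spokoiny (2001). In a randomized experiment, regression noise has order $n^{-1/2}$ in this norm.

**Theorem 1.** *Let Assumptions 1 and 4 hold, and let $V\subset\mathcal T$ be a box. There are a constant $C$ and a finite family $\mathcal B(V)$ of boxes in $\mathcal U$, one of which contains $q_0^{-1}(V)$, with the following property. For every continuous $h$ there is a number $\kappa$ such that*

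$$\max_{z,\;B\in\mathcal B(V)}\|h\circ q_z-\kappa\|_B\le C\Delta(h),\qquad \Delta(h):=\max_{z,\;B\in\mathcal B(V)}\|h\circ q_z-h\circ q_0\|_B .$$

*Also $\|h-\kappa\|_V\le C\Delta(h)$. Both inequalities remain true if $\omega$ is replaced by the constant $1$.*

Apply the theorem to the difference of two candidates for $g$. An error in the local effects (2) then produces an error of at most the same order in $g$, at all scales at once.

Call $w$ an *admissible weight* if it is a finite sum of terms $m\,1_R$, with $m\in C^d(V)$ and $R\subset V$ a box. The functionals $\int wg$ include differences of bin averages, effects of replacing one smooth dose density on $V$ by another, and average derivatives with smooth weights vanishing on the boundary of $V$.

Suppose $\int w=0$. Since $\omega(v)\ge\sqrt v$, Theorem 1 and the Cauchy–Schwarz inequality bound $|\int wh|$ by a multiple of the $L^2$ norm of the differences $h\circ q_z-h\circ q_0$. The Hahn–Banach theorem gives square-integrable $\psi_z$ with

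$$\int wg=\sum_{z=1}^K\int\psi_z(u)\{g(q_z(u))-g(q_0(u))\}\,du.$$

For $d=1$, every such population effect is therefore a linear combination, with square-integrable weights, of the local effects (1).

## 3 Stable Identification with Non-separable Outcomes

We treat means and quantiles together. Let $\rho(Y,y)=y-Y$ for means, and $\rho(Y,y)=1(Y\le y)-\alpha$ for the $\alpha$ quantile. Fix a box $Q\subset\mathcal U$, and define the target $g$ by

$$\mathbb E[\rho(Y_t,g(t))\,|\,U\in Q]=0.$$

In the closed setup we may take $Q=\mathcal U$, so that $g$ is the population mean or quantile dose-response function. In the open setup, $Q$ trims extreme ranks. Under Assumption 3, trimming changes $g$ only by a constant. Let $f_U$ be the density of $U$.

**Assumption N1 (Outcome index).** *There are functions $r(t,y)$ and $\Phi(u,v)$, nondecreasing in their last arguments, such that $r(t,g(t))=0$ and*

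$$f_U(u)\,\mathbb E[\rho(Y_t,y)|U=u]=\Phi(u,r(t,y)).$$

For means, Assumption 3 gives N1 with $r(t,y)=y-g(t)$. For quantiles, suppose $Y_t=G(t,\varepsilon_t)$, where $G$ is invertible and increasing in the continuous scalar $\varepsilon_t$, and the law of $\varepsilon_t$ given $U$ does not depend on $t$. This is outcome rank similarity (Chernozhukov and Hansen, 2005). Then N1 holds with $r(t,y)=G^{-1}(t,y)-e_\alpha$, where $e_\alpha$ is the $\alpha$ quantile of $\varepsilon_t$ given $U\in Q$. The outcome model of Torgovitsky (2015) and D'Haultfœuille and Février (2015) is the case in which $\varepsilon_t$ does not vary with $t$.

Let $V\supset q_0(Q)$ be the box of doses of interest. Let $B^*\subset\mathcal U$ be a box containing $Q$ and, when Assumption 4 holds, all members of $\mathcal B(V)$. Let the box $B^+\subset\mathcal U$ be a neighborhood of $B^*$, and let the box $W\subset\mathcal T$ contain every $q_z(B^+)$. In the closed setup one can take all of these boxes to be the full supports. In the open setup the requirement is that the estimator trims sufficiently little. Let $\mathcal G$ be the Hölder ball on $W$ of order $s>d$ and radius $L$.

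**Assumption N2 (Regularity).** *For a constant $\bar L$, the following hold for $u\in B^+$ and $t\in W$.*

*(i) $g\in\mathcal G$, $f_U\le\bar L$ and $\Pr(Z=z)\ge1/\bar L$. For means, $|Y|\le\bar L$.*

*(ii) $r$ is $\bar L$-Lipschitz on $W\times[-2L,2L]$, and $\Phi$ is $\bar L$-Lipschitz over the corresponding values of $r$.*

*(iii) On $|v|\le1/\bar L$, the functions $v\mapsto r(t,g(t)+v)$ and $v\mapsto\Phi(u,v)$ have first derivative at least $1/\bar L$ and second derivative bounded by $\bar L$. Their derivatives at zero, $r_1(t)$ and $\Phi_1(u)$, have $C^d$ norms at most $\bar L$.*

For a candidate $\tilde g$, let $M_z(R,\tilde g)=\mathbb E[\rho(Y,\tilde g(T))1(U\in R)|Z=z]$. Define the discrepancy

$$D(\tilde g):=|M_0(Q,\tilde g)|+\max_z\sup_{R\subset B^*}\frac{|M_z(R,\tilde g)-M_0(R,\tilde g)|}{\omega(|R|)}.$$

It depends only on the distribution of the observables. Since $M_z(R,g)=\int_R\Phi(u,0)du$ for every $z$, we have $D(g)=0$.

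**Theorem 2.** *Let Assumptions 1, 2, 4, N1 and N2 hold. Then*

$$\|\tilde g-g\|_V\le C\,D(\tilde g)\qquad\text{for all }\tilde g\in\mathcal G.$$

*The constant depends only on the first stage, the boxes and $(s,L,\bar L)$.*

The inequality holds on all of $\mathcal G$, although the quantile moments are nonlinear in $\tilde g$.

## 4 Estimation and Inference

### 4.1 Estimation

Let $(Y_i,T_i,Z_i)$, $i\le n$, be i.i.d., and let $n_z$ be the size of arm $z$. Put $v_n=(\log n)/n$. All minimizations are to within $1/n$.

**Step 1.** Let $\hat U_{ij}$ be the rank of $T_{ij}$ within its arm, divided by the arm size.

**Step 2.** Compute

$$\hat M_z(R,\tilde g)=\frac1{n_z}\sum_{i:Z_i=z}\rho(Y_i,\tilde g(T_i))\,1(\hat U_i\in R,\ T_i\in W).$$

Define $\hat D$ as $D$, with $\hat M_z$ in place of $M_z$ and with the supremum restricted to $|R|\ge v_n$. Let $\hat g$ minimize $\hat D$ over $\mathcal G$. Multiscale fitting of this kind is known in exogenous regression; see Grasmair, Li and Munk (2018).

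**Step 3.** This step is needed only to obtain a normal limit for $\theta=\int wg$, where $w$ is admissible. It is a minimax bias correction in the spirit of Hirshberg and Wager (2021).

Let $B'\subset B^*$ be a box containing the members of $\mathcal B(V)$. Let $\mathcal I$ be the compact space consisting of a point $*$ and the pairs $(z,R)$, where $z\ge1$ and $R\subset B'$ is a possibly degenerate box. Put $\hat m(*,\tilde g)=\hat M_0(Q,\tilde g)$ and $\hat m((z,R),\tilde g)=\hat M_z(R,\tilde g)-\hat M_0(R,\tilde g)$. For a finite signed measure $\nu$ on $\mathcal I$, define

$$\hat\theta(\nu,\tilde g)=\int w\tilde g-\int\hat m(\cdot,\tilde g)\,d\nu,\qquad \Pi(\nu)=\|\nu\|_{TV}+\sum_{k\ge1}2^{-k}\Big(\int\chi_k\,d\nu\Big)^2,$$

where $(\chi_k)$ is dense in the unit ball of $C(\mathcal I)$. Let $\hat\nu$ minimize

$$n^{1/4}\sup_{h\in\mathcal G}\big|\hat\theta(\nu,\hat g+n^{-1/4}h)-\hat\theta(\nu,\hat g)\big|+n^{-1/8}\Pi(\nu),\tag{3}$$

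and set $\hat\theta=\hat\theta(\hat\nu,\hat g)$.

### 4.2 Asymptotic Theory

Let $\mathcal P$ be the set of laws that satisfy Assumptions 1, 2, N1 and N2 with a given first stage $(q_z)$ and given boxes and constants. The estimators do not use $(q_z)$. Probabilities are outer probabilities where necessary.

**Theorem 3.** *Let Assumption 4 hold. Then, uniformly over $\mathcal P$,*

$$\|\hat g-g\|_V=O_p(n^{-1/2}).$$

*Consequently, $\int w(\hat g-g)=O_p(n^{-1/2})$ for every admissible weight, and*

$$\sup_{R\subset V}\Big|\int_R(\hat g-g)\Big|=O_p(n^{-1/2}),\qquad\sup_{V}|\hat g-g|=O_p\Big(\Big(\frac{\log n}{n}\Big)^{s/(2s+d)}\Big).$$

These are the optimal rates when $T$ is randomly assigned; see Stone (1982) for the uniform rate.

The proof also gives a conservative confidence set, $\{\tilde g\in\mathcal G:\hat D(\tilde g)\le A/\sqrt n\}$. For any level below one, there is an $A$ that does not depend on the first stage and gives at least that asymptotic coverage, whether or not Assumption 4 holds. When it holds, all members of the set satisfy the bounds of Theorem 3.

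**Theorem 4.** *Fix a law in $\mathcal P$, and let Assumption 4 hold. Suppose $B^*$ also contains the members of $\mathcal B(V')$, for a box $V'$ that is a neighborhood of every $q_z(B')$. Then $\sqrt n(\hat\theta-\theta)\overset{d}{\longrightarrow}\mathcal N(0,\sigma^2)$ for a finite $\sigma^2$.*

The extra condition on $B^*$ is automatic in the closed setup with full supports. When $\sigma>0$, subsampling (Politis and Romano, 1994) gives confidence intervals for $\theta$ with asymptotically exact coverage.

## 5 Limits of a Binary IV and of Location Shifts

In this section $d=1$ and the $q_z$ are $C^\infty$. Let $I\subset\mathcal T$ be an open interval that every matching map sends onto itself. The first stage is a *transformation model on $I$* if there are a smooth diffeomorphism $\Lambda:I\to\mathbb R$ and numbers $a_z$ such that

$$\Lambda(q_z(u))=a_z+\Lambda(q_0(u))\qquad\text{whenever }q_0(u)\in I.$$

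The usual linear first stage is an example.

**Lemma 1.** *If $K=1$, the first stage is a transformation model on every maximal interval on which the two treatment CDFs differ.*

**Theorem 5.** *Let $K\le2$, and let the first stage be a transformation model on $I$. Let $\bar L$ be sufficiently large. For intervals $J,J'\subset I$, put $\theta=|J|^{-1}\int_Jg-|J'|^{-1}\int_{J'}g$. For almost every choice of the four endpoints, every estimator $\tilde\theta$ and every $A<\infty$,*

$$\liminf_{n\to\infty}\ \sup_{P\in\mathcal P}P\big(\sqrt n\,|\tilde\theta-\theta|>A\big)\ge\tfrac12 .$$

*This holds for means and for quantiles, even if the first stage is known.*

The same proof applies when $d>1$, with perturbations that depend on one coordinate only. Three is therefore the smallest number of instrument values for which Theorem 3 can hold, in every dimension. With three values, the positive and negative results meet.

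**Theorem 6.** *Let $K=2$, and suppose that one of the following holds.*

*(a) $\mathcal T=\mathbb R$ and the three arms belong to one location-scale family.*

*(b) $\mathcal T=[0,1]$ and the three treatment densities are positive and real analytic on $[0,1]$. The densities are not all equal at $0$ and not all equal at $1$, and the three CDFs do not all agree at any point of $(0,1)$.*

*If $q_1\circ q_0^{-1}$ and $q_2\circ q_0^{-1}$ commute, the first stage is a transformation model on some interval, and Theorem 5 applies. Otherwise Assumption 4 holds, and Theorems 1–4 apply.*

## 6 Conclusion

Under treatment rank similarity and a standard outcome restriction, three encouragement arms can match the convergence rates of a direct experiment on a vector of continuous treatments. Two arms cannot. For design, the results favor arms that change the spread of the treatment as well as its level.

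The results concern rates. The constants can be large when the first stage is close to a transformation model, and we do not claim semiparametric efficiency or fast computation. Unlike the doubly robust estimands of Dong and Lee (2023), ours need treatment rank similarity and a restriction on the outcome. Efficient estimation, and the choice of arms that minimizes its variance, are natural next questions.

## Supplementary Appendix

Section S.1 proves the identification results, Section S.2 the estimation results, and Section S.3 the results of Section 5. Constants $C,c>0$ may change from line to line.

### S.1 Proofs: Identification

**Notation and three inequalities.** Let $\eta(v)=\omega(v)/v$. The function $\omega$ is nondecreasing, and for $a\ge1$,

$$\omega(av)\le a^{1/2}\omega(v),\qquad\eta(av)\le a^{-1/2}\eta(v).$$

The proof of Theorem 1 uses only these properties, which also hold for $\omega\equiv1$.

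For $S\subset\{1,\dots,d\}$, let $\partial_S=\prod_{j\in S}\partial_j$. Let $R$ have lower corner $a$ and side lengths $\ell_j$. If all $\partial_Sm$ are continuous on $R$, then

$$m(t)=\sum_S\int_{\prod_{j\in S}[a_j,t_j]}\partial_Sm(x_S,a_{-S})\,dx_S.$$

Fubini's theorem gives

$$\Big|\int_Rmh\Big|\le\Big(\sum_S\sup_R|\partial_Sm|\prod_{j\in S}\ell_j\Big)\sup_{R'\subset R}\Big|\int_{R'}h\Big|.\tag{S.1}$$

A componentwise $C^2$ diffeomorphism $\gamma$ maps boxes in $B$ to boxes of comparable volume, and the Jacobian of its inverse has continuous mixed derivatives. Hence

$$\|mh\|_B\le C\|h\|_B,\qquad\|h\circ\gamma\|_B\le C\|h\|_{\gamma(B)}.\tag{S.2}$$

Finally, let $h$ lie in a fixed Hölder ball of order $\sigma$ on $B$, where $\sigma=1$ means Lipschitz. For all small $\delta$,

$$\sup_B|h|\le C\{\delta^\sigma+\eta(\delta^d)\|h\|_B\}.\tag{S.3}$$

To see this, take a cube in $B$ of side $\delta$ containing $t$. On it take the polynomial kernel $m$ that reproduces the value at $t$ of polynomials of degree less than $\sigma$. By scaling, $|\partial_Sm|\le C\delta^{-d-|S|}$. Then $|h(t)-\int mh|\le C\delta^\sigma$, and (S.1) bounds $\int mh$.

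**Proof of Theorem 1:** Enlarge $V$ so that it is a neighborhood of $V_0$. By Assumption 4(i) and compactness, there are $r_0>0$ and a finite set $\Gamma_1$ of chains with the following property. Every box $R\subset V$ with sides at most $r_0$ has a chain $\gamma\in\Gamma_1$ with $\gamma(R)\subset V$ and $\gamma_j'\ge2$ on $R$ for all $j$. Take $r_0$ smaller than the sides of $V$. Choose $\beta\ge1$ such that $|\sigma_j''/\sigma_j'|\le\beta/4$ on $V$ whenever $\sigma^{-1}\in\Gamma_1$.

Call a probability density $p$ *regular* if it is supported and positive on a box $R\subset V$ with sides at most $r_0$, and its mixed derivatives are continuous there and satisfy

$$|\partial_Sp|\le\beta^{|S|}p\qquad\text{for all }S.$$

Call it *strictly regular* if this holds with $3\beta/4$ in place of $\beta$. Call it *large* if all sides of $R$ are at least $r_0/2$. A regular density satisfies $c/|R|\le p\le C/|R|$ on $R$. Write $\langle p,h\rangle=\int ph$, and write $\gamma_*p$ for the image density under $\gamma$.

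*Step 1: the family $\mathcal B(V)$.* Cut $V$ into a finite grid of cells with sides at most $r_0/4$. The support of every large density contains a cell. For each ordered pair of cells $(P,P')$, Assumption 4(ii) gives a chain $\gamma$ and a smooth probability density $\pi$, supported inside $P$, such that $\gamma_*\pi$ is supported inside $P'$. Let $\Gamma_2$ be the finite set of these chains.

Write each $\gamma\in\Gamma_1\cup\Gamma_2$ as a composition of matching maps. Let the $i$th map be $q_{z_i'}\circ q_{z_i}^{-1}$, and let $\gamma^{(i)}$ be the composition of the first $i$ maps. Let $\mathcal B(V)$ consist of $q_0^{-1}(V)$ and all the boxes $q_{z_i}^{-1}(\gamma^{(i-1)}(V))$. We have

$$h\circ\gamma^{(i)}-h\circ\gamma^{(i-1)}=(h\circ q_{z_i'}-h\circ q_{z_i})\circ q_{z_i}^{-1}\circ\gamma^{(i-1)}.$$

Writing $\Delta=\Delta(h)$, we obtain from (S.2), for all these chains and all $i$,

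$$\|h\circ\gamma^{(i)}-h\|_V\le C\Delta.\tag{S.4}$$

*Step 2: expansion.* Let $p$ be regular on $R$, with sides $\ell_j$. Take the chain $\gamma\in\Gamma_1$ assigned to $R$, and let $\sigma=\gamma^{-1}$. Then $\gamma_*p=(p\circ\sigma)\prod_j\sigma_j'$, and

$$\frac{\partial_S\gamma_*p}{\gamma_*p}=\sum_{S'\subset S}\Big(\frac{\partial_{S'}p}{p}\circ\sigma\Big)\prod_{j\in S'}\sigma_j'\prod_{j\in S\setminus S'}\frac{\sigma_j''}{\sigma_j'}.$$

The absolute value is at most $(\beta/2+\beta/4)^{|S|}$. Cut each side of $\gamma(R)$ that exceeds $r_0$ into equal parts with length in $[r_0/2,r_0]$. This writes $\gamma_*p$ as a convex combination $\sum c_ip_i$ of strictly regular densities, whose $j$th sides are at least $\min(2\ell_j,r_0/2)$. By (S.1) and (S.4),

$$\Big|\langle p,h\rangle-\sum_ic_i\langle p_i,h\rangle\Big|=|\langle p,h-h\circ\gamma\rangle|\le C\eta(|R|)\Delta.\tag{S.5}$$

Repeat this operation on every piece. After $k$ rounds the $j$th sides are at least $\min(2^k\ell_j,r_0/2)\ge\ell_j/2$. Let $k^*$ be the first $k\ge0$ with $2^k\min_j\ell_j\ge r_0/2$. For $k<k^*$ every piece has volume at least $2^{k-d}|R|$, so the next round costs at most $C2^{-k/2}\eta(|R|)\Delta$. After $k^*$ rounds all pieces are large. Summing the geometric series shows that $\langle p,h\rangle$ is within $C\eta(|R|)\Delta$ of a convex combination of values $\langle p',h\rangle$ with $p'$ large and regular.

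*Step 3: coupling.* Let $\Omega$ be the supremum of $\langle p-p',h\rangle$ over large regular $p,p'$. It is finite because $h$ is bounded on $V$.

Suppose first that $p,p'$ are large and strictly regular. Choose a cell in each support, and take the corresponding $\gamma$ and $\pi$ from Step 1. Both densities are uniformly bounded below on their supports, and they satisfy the derivative bounds with uniform slack. Only finitely many pairs $(\gamma,\pi)$ occur. So there is a fixed $c_0\in(0,1)$ such that

$$\frac{p-c_0\pi}{1-c_0}\quad\text{and}\quad\frac{p'-c_0\gamma_*\pi}{1-c_0}$$

are large and regular. Therefore

$$\langle p-p',h\rangle\le(1-c_0)\Omega+c_0|\langle\pi,h-h\circ\gamma\rangle|\le(1-c_0)\Omega+C\Delta.$$

By (S.5), any large regular density can be replaced by a mixture of large strictly regular ones at cost $C\Delta$. Hence $\Omega\le(1-c_0)\Omega+C\Delta$, and so $\Omega\le C\Delta$.

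*Step 4: conclusion.* Let $\kappa=\langle p_0,h\rangle$ for one large regular $p_0$. Apply Steps 2 and 3 to the uniform density on a box $R\subset V$ with sides at most $r_0$. Since $\eta$ is bounded below on $(0,|V|]$, we get $|\int_R(h-\kappa)|\le C\omega(|R|)\Delta$. Every box in $V$ splits into a bounded number of such boxes, so $\|h-\kappa\|_V\le C\Delta$.

By (S.4), also $\|h\circ\gamma^{(i-1)}-\kappa\|_V\le C\Delta$. By (S.2), each $B\in\mathcal B(V)$ therefore has an arm $z$ with $\|h\circ q_z-\kappa\|_B\le C\Delta$. The definition of $\Delta$ extends this bound to the other arms. ∎

The next lemma is used for both Proposition 1 and Theorem 6. Let $\mathcal T^\circ$ be the interior of $\mathcal T$ in $\mathbb R^d$.

**Lemma S.1.** *Suppose a smooth componentwise change of variables $t\mapsto y$ maps $\mathcal T^\circ$ onto a product of intervals that are unbounded above. Suppose that in these coordinates there are chains $\varphi,k_1,\dots,k_d$ whose components satisfy, as $x\to\infty$,*

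$$\varphi_j'(x)\to\mu_j>1,\qquad k_{ij}(x)-x\to v_{ij},\qquad x\{k_{ij}'(x)-1\}\to0,$$

*where the vectors $v_i=(v_{ij})_j$ are linearly independent. Suppose also that every point of $\mathcal T^\circ$ has images under chains with $\min_jy_j$ arbitrarily large. Then Assumption 4(ii) holds, and Assumption 4(i) holds for all $t\in\mathcal T^\circ$.*

**Proof:** Use the Euclidean norm. Since the $v_i$ span $\mathbb R^d$, there are $r_0,c>0$ such that every $x$ with $|x|\ge r_0$ satisfies $|x\pm v_i|\le|x|-2c$ for some $i$ and some sign. Let $N$ be large, and let $O$ be the closed ball of radius $r_0$ about $y^*=(N,\dots,N)$. On the region $\{\min_jy_j\ge N/2\}$, each $k_i^{\pm1}$ is within $c$ of translation by $\pm v_i$, and its component derivatives are $1+o(1/N)$.

Let $\min_jy_j\ge N$. Mark points at spacing at most one on the segment from $y$ to $y^*$. From within distance $r_0$ of one mark, at most $1+1/c$ applications of the maps $k_i^{\pm1}$ bring us within $r_0$ of the next, with the distance decreasing at each step. So a composition of at most $C(1+|y-y^*|)$ such maps carries $y$ into $O$. All intermediate points have coordinates at least $N-r_0-1$. In particular, every point of $\mathcal T^\circ$ has an image in $O$.

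Now let $y\in O$. The coordinates of $\varphi(y)$ are $(\mu_j+o(1))N\ge N$, so $O(N)$ further maps return it to $O$. Call the resulting chain $\gamma_y$. The map $\varphi$ sends the cube $y+[-2r_0,2r_0]^d$ to a box with bounded sides. Each further map changes side lengths by a factor $1+o(1/N)$. By induction the boxes keep bounded sides and stay in the region. Thus the component derivatives of $\gamma_y$ on the cube are $\mu_j+o(1)$. Fix $N$ so that they all exceed some $\mu>1$, uniformly in $y\in O$.

Iterating these return chains keeps $y$ in $O$ and makes all derivatives arbitrarily large. The change of variables has derivatives bounded above and below on $O$. This proves (i), with $V_0$ a box containing the preimage of $O$.

The same iteration sends any neighborhood of $y$ onto a set that eventually contains a cube of half-side $2r_0$ centered in $O$, and hence contains $O$. So every nonempty open set has an image containing $O$. Since chains form a group, (ii) follows. ∎

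**Proof of Proposition 1:** In case (a), use $y=t$. Every chain is then affine.

In case (b), use $y_j=1/t_j$. Dropping subscripts, the density is $b(1+2at+O(t^2))$ and the CDF is $F(t)=bt(1+at+O(t^2))$. With $v=1/F(t)$, this gives

$$y=a+bv+O(1/v),\qquad dy/dv=b+O(v^{-2}).$$

Maps with such expansions are closed under composition and inversion, and their affine parts compose. So every chain has such an expansion, with the same affine part as in case (a).

Let $\varphi=q_1\circ q_0^{-1}$. Its slopes are $\mu_j=b_{1j}/b_{0j}>1$. In coordinate $j$, the affine parts of $\varphi$ and $q_2\circ q_0^{-1}$ commute exactly when

$$(a_{2j}-a_{0j})(b_{1j}-b_{0j})=(a_{1j}-a_{0j})(b_{2j}-b_{0j}),$$

which is collinearity. Hence the affine part of their commutator $k$ is translation by a vector $x$ with no zero coordinate. The affine part of $k_i=\varphi^{i-1}\circ k\circ\varphi^{1-i}$ is translation by $(\mu_j^{i-1}x_j)_j$. These $d$ vectors are independent by the Vandermonde determinant.

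In case (a), these translations move any point to points with all coordinates arbitrarily large. In case (b), $\varphi_j(t)<t$ on $(0,1)$, so iterating $\varphi$ sends every $t_j$ to $0$ and every $y_j$ to infinity. Lemma S.1 applies in both cases. ∎

**Proof of Theorem 2:** Let $h=\tilde g-g$ and $e(t)=r(t,\tilde g(t))$. Since $Z\perp(U,\varepsilon)$, Assumption N1 gives

$$M_z(R,\tilde g)=\int_R\Phi(u,e(q_z(u)))\,du,\qquad\int_Q\Phi(u,0)\,du=0.\tag{S.6}$$

The function $e$ and these integrands are uniformly Lipschitz. Let $|h|_\infty$ be the supremum of $|h|$ over the boxes $q_z(B)$, for $B\in\mathcal B(V)$ and all $z$. Let $\|h\|$ be the maximum of $\|h\|_{q_z(B)}$ over the same boxes.

*Step 1: global bound.* We show that $|h|_\infty=o(1)$ as $D(\tilde g)\to0$, uniformly in $\tilde g$ and in the law. By (S.3) with $\sigma=1$,

$$\sup_{u\in B^*}|\Phi(u,e(q_z(u)))-\Phi(u,e(q_0(u)))|=o(1).$$

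Let $\bar e$ be $e$ truncated to $[-1/\bar L,1/\bar L]$. By monotonicity of $\Phi$ and N2(iii), $|\bar e\circ q_z-\bar e\circ q_0|$ is at most $\bar L$ times this supremum on $B^*$. So $\Delta(\bar e)=o(1)$. Theorem 1 and (S.3) give $|\bar e-\kappa|_\infty=o(1)$ for some $\kappa$.

If $\kappa\ge2\delta$ for a fixed $\delta>0$, then eventually $e\ge\bar e\ge\delta$ on $q_0(Q)$. By (S.6), $M_0(Q,\tilde g)\ge|Q|\delta/\bar L$, which contradicts $D(\tilde g)\to0$. The case $\kappa\le-2\delta$ is symmetric. Hence $|\bar e|_\infty=o(1)$, and so $|e|_\infty=o(1)$. Monotonicity of $r$ and N2(iii) give $|h|_\infty\le\bar L|e|_\infty=o(1)$.

*Step 2: local bound.* On the boxes of $\mathcal B(V)$, Taylor's theorem gives

$$\Phi(u,e(q_z(u)))=\Phi(u,0)+\Phi_1(u)\,(r_1h)(q_z(u))+O(|h|_\infty^2).\tag{S.7}$$

Put $\epsilon=D(\tilde g)+|h|_\infty^2$. Multiplying by $1/\Phi_1$ and using (S.2), we get $\Delta(r_1h)\le C\epsilon$. Theorem 1 gives $\|r_1h-\kappa\|\le C\epsilon$ for a new $\kappa$. Then $M_0(Q,\tilde g)=\kappa\int_Q\Phi_1+O(\epsilon)$, so $|\kappa|\le C\epsilon$. Multiplying by $1/r_1$ gives

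$$\|h\|\le C\{D(\tilde g)+|h|_\infty^2\}.$$

Apply (S.3) with $\sigma=s$ and $\delta^{s+d/2}=\|h\|$. Since $2s/(2s+d)>2/3$, we get $|h|_\infty^2\le C\|h\|^{4/3}$. By Step 1, $\|h\|\le C|h|_\infty=o(1)$, so this term can be absorbed on the left. This proves the theorem when $D(\tilde g)$ is below a fixed threshold. Above the threshold it holds because $\mathcal G$ is bounded. ∎

### S.2 Proofs: Estimation and Inference

We use two standard inequalities. Let $\mathcal F$ be a class of functions bounded by a fixed constant, with $Pf^2\le\delta^2$. Let $\mathbb G_n$ be its empirical process, and let $\mathcal J=\int_0^\delta\{1+\log N_{[\,]}(x,\mathcal F,L^2(P))\}^{1/2}dx$. Then

$$\mathbb E\|\mathbb G_n\|_{\mathcal F}\le C\mathcal J\Big(1+\frac{\mathcal J}{\delta^2\sqrt n}\Big)$$

(van der Vaart and Wellner, 1996, Lemma 3.4.2). Also, with probability at least $1-e^{-x}$,

$$\|\mathbb G_n\|_{\mathcal F}\le C\big(\mathbb E\|\mathbb G_n\|_{\mathcal F}+\delta\sqrt x+x/\sqrt n\big)$$

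(Talagrand's inequality; see Bousquet, 2002).

**Lemma S.2.** *Uniformly over $\mathcal P$,*

$$\max_z\ \sup_{\tilde g\in2\mathcal G}\ \sup_{R\subset B^*,\,|R|\ge v_n}\frac{|\hat M_z(R,\tilde g)-M_z(R,\tilde g)|}{\omega(|R|)}=O_p(n^{-1/2}).$$

*Without the denominator, the same bound holds over all $R\subset B^*$.*

**Proof:** Condition on the instruments and fix an arm. We may assume $n_z\ge cn$.

*Step 1: known ranks.* Let $\tilde M_z$ be $\hat M_z$ with the true ranks $U_i$. For $v_n\le v\le1$, consider the class

$$\mathcal F_v=\{\rho(Y,\tilde g(T))1(U\in R):\ \tilde g\in2\mathcal G,\ R\subset B^+,\ |R|\le v\}.$$

Its members are bounded and have second moments at most $Cv$.

The ball $2\mathcal G$ is covered by $\exp(Cx^{-2d/s})$ brackets of width $x^2$ in the supremum norm (van der Vaart and Wellner, 1996, Theorem 2.7.1). The residual is monotone in its second argument. By N2(ii), such a bracket contributes squared $L^2$ width at most $Cx^2v$ on a box of volume at most $2v$. The boxes are covered by $(C/(x^2v))^{2d}$ pairs of inner and outer grid boxes whose volumes differ by at most $x^2v$. So, for $0<x\le1$,

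$$\log N_{[\,]}(Cx\sqrt v,\mathcal F_v,L^2)\le C\{x^{-2d/s}+\log(1/(xv))\}.$$

Since $s>d$, we have $\mathcal J\le C\omega(v)$. Also $\log(e+1/v)\le Cnv$. The two standard inequalities give, for $A\ge1$,

$$\Pr\{\|\mathbb G_n\|_{\mathcal F_v}>CA\,\omega(v)\}\le(e+1/v)^{-A}.$$

Sum over dyadic $v$. Outside an event whose probability tends to zero as $A\to\infty$,

$$|\tilde M_z(R,\tilde g)-M_z(R,\tilde g)|\le CAn^{-1/2}\omega(|R|\vee v_n)\quad\text{for all }R\subset B^+,\ \tilde g\in2\mathcal G.\tag{S.8}$$

The same argument, with $\rho$ replaced by $1$, gives this bound for the empirical measure of each $U_j$ on subintervals of $[0,1]$. We work on the event where all these bounds hold, and let constants depend on $A$.

*Step 2: estimated ranks.* Let $G_j$ be piecewise linear, with $G_j(0)=0$ and with $G_j(i/n_z)$ equal to the $i$th order statistic of $U_j$ in the arm. Then $\hat U_i\in R$ exactly when $U_i\in\hat R:=G(R)$.

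An interval of length $\ell$ is mapped by $G_j$ to one of empirical mass $\ell+O(1/n)$. The length $\hat\ell$ of the image therefore satisfies

$$|\hat\ell-\ell|\le Cn^{-1/2}\omega(\hat\ell\vee v_n).$$

In particular $\sup_x|G_j(x)-x|\le Cn^{-1/2}$. So for large $n$, $\hat R\subset B^+$ and $\hat M_z(R,\tilde g)=\tilde M_z(\hat R,\tilde g)$. With (S.8), this proves the second statement of the lemma.

If $\ell\ge v_n$, then $n^{-1/2}\omega(\ell)\le C\ell$. When $\hat\ell>\ell$, the last display gives $\hat\ell\le\ell+C(\hat\ell\ell)^{1/2}$. Hence $\hat\ell\le C\ell$ in all cases, and $|\hat\ell/\ell-1|\le Cn^{-1/2}\eta(\ell)$.

If $|R|\ge v_n$, every side of $R$ is at least $|R|$, and $n^{-1/2}\eta(|R|)\le C$. Multiplying over the sides gives

$$\big||\hat R|-|R|\big|\le Cn^{-1/2}\omega(|R|)\le C|R|.$$

The integrand in (S.6) is bounded and Lipschitz. The affine change of variables from $R$ to $\hat R$ moves points by at most $Cn^{-1/2}$. Therefore

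$$|M_z(\hat R,\tilde g)-M_z(R,\tilde g)|\le C\big||\hat R|-|R|\big|+Cn^{-1/2}|R|\le Cn^{-1/2}\omega(|R|).$$

Combining this with (S.8) at $\hat R$ proves the first statement. ∎

**Proof of Theorem 3:** Boxes with $|R|<v_n$ contribute at most $C/\eta(v_n)\le Cn^{-1/2}$ to $D$. By Lemma S.2, $\sup_{\mathcal G}|\hat D-D|=O_p(n^{-1/2})$. Since $D(g)=0$ and $\hat D(\hat g)\le\hat D(g)+1/n$, we get $D(\hat g)=O_p(n^{-1/2})$. Theorem 2 gives the first claim. The bounds on integrals follow from (S.1). The uniform bound follows from (S.3) with $\delta=(\log n/n)^{1/(2s+d)}$.

The same reasoning applies to every member of the confidence set. For coverage, run the proof of Lemma S.2 with the single function $g$. The integrand in (S.6) is then $\Phi(u,0)$, so the bound on $\sqrt n\hat D(g)$ does not involve the first stage. ∎

**Proof of Theorem 4:** For continuous $h$, define $\mathcal Lh\in C(\mathcal I)$ by

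$$\mathcal Lh(*)=\int_Q\Phi_1\cdot(r_1h)\circ q_0,\qquad\mathcal Lh(z,R)=\int_R\Phi_1\cdot\{(r_1h)\circ q_z-(r_1h)\circ q_0\}.$$

*Step 1: a representer.* Repeat Step 2 of the proof of Theorem 2 without the remainder, using Theorem 1 with $\omega\equiv1$. With (S.1), this gives $|\int wh|\le C\sup_{\mathcal I}|\mathcal Lh|$. By the Hahn–Banach and Riesz theorems, the set

$$\mathcal N=\Big\{\nu:\ \int wh=\int\mathcal Lh\,d\nu\ \text{ for all continuous }h\Big\}$$

is nonempty. It is convex and weak-$*$ closed. The penalty $\Pi$ is strictly convex and has weak-$*$ compact sublevel sets. So it has a unique minimizer $\nu^*$ on $\mathcal N$.

*Step 2: convergence of $\hat\nu$.* Let $\hat h=\hat g-g$. Theorem 3 on $V'$ gives $\|\hat h\|_{V'}=O_p(n^{-1/2})$ and $\sup_{V'}|\hat h|^2=o_p(n^{-1/2})$. By Lemma S.2 and the expansion (S.7) on $B'$, the objective (3) equals

$$\zeta(\nu)+O_p(n^{-1/4})\|\nu\|_{TV}+n^{-1/8}\Pi(\nu),\qquad\zeta(\nu):=\sup_{h\in\mathcal G}\Big|\int wh-\int\mathcal Lh\,d\nu\Big|,$$

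uniformly in $\nu$. Comparison with $\nu^*$ gives $\zeta(\hat\nu)=o_p(1)$ and $\Pi(\hat\nu)\le\Pi(\nu^*)+o_p(1)$. Both functions are weak-$*$ lower semicontinuous. The span of $\mathcal G$ is dense in $C(W)$, so $\zeta$ vanishes exactly on $\mathcal N$. By compactness, $\hat\nu\to\nu^*$ weak-$*$ in probability, and $\|\hat\nu\|_{TV}=O_p(1)$.

*Step 3: the moment process.* The class $\mathcal F_1$ has a finite bracketing integral, so it is Donsker. Uniformly in $R\subset B'$,

$$(\tilde M_z-M_z)(\hat R,\hat g)=(\tilde M_z-M_z)(R,g)+o_p(n^{-1/2}).$$

The symmetric difference of $\hat R$ and $R$ has volume $O_p(n^{-1/2})$, and $\hat g$ is uniformly consistent on $V'$. Hence

$$M_z(\hat R,\hat g)-M_z(R,\hat g)=M_z(\hat R,g)-M_z(R,g)+o_p(n^{-1/2}).$$

The function $M_z(R,g)$ is continuously differentiable in the endpoints of $R$. Also $G_j(x)-x=-\{\tilde F_j(x)-x\}+o_p(n^{-1/2})$ uniformly, where $\tilde F_j$ is the empirical CDF of $U_j$ in the arm. Thus $(\hat M_z-M_z)(R,\hat g)$ equals, up to $o_p(n^{-1/2})$, a centered sample average over a Donsker class that is $L^2$-continuous in $R$. Together with (S.7), this gives

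$$\sqrt n\,\hat m(\cdot,\hat g)=\sqrt n\,\mathcal L\hat h+\mathbb X_n+o_p(1)$$

uniformly on $\mathcal I$. Here $\mathbb X_n$ converges weakly to a centered Gaussian process $\mathbb X$ with continuous paths.

*Step 4: the limit.* We have $|\mathcal L\hat h(z,R)|\le C\omega(|R|)\|\hat h\|_{V'}$. Integrals over two nearby boxes differ by integrals over at most $2d$ thin boxes. So $\sqrt n\,\mathcal L\hat h$ is tight in $C(\mathcal I)$. Since $\nu^*\in\mathcal N$,

$$\sqrt n(\hat\theta-\theta)=\int\sqrt n\,\mathcal L\hat h\,d(\nu^*-\hat\nu)-\int\mathbb X_n\,d\hat\nu+o_p(1).$$

Weak-$*$ convergence of bounded measures is uniform on compact subsets of $C(\mathcal I)$. So the first term is $o_p(1)$. By asymptotic equicontinuity of $\mathbb X_n$, we may replace $\hat\nu$ by $\nu^*$ in the second. The limit is $-\int\mathbb X\,d\nu^*$, a centered normal variable. ∎

### S.3 Proofs: Impossibility and the Dichotomy

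**Proof of Lemma 1:** The map $\varphi=q_1\circ q_0^{-1}$ sends the interval $I$ onto itself and has no fixed point in it. Fix $t_0\in I$. Let $\chi\ge0$ be smooth, compactly supported in $I$, and positive on the closed interval between $t_0$ and $\varphi(t_0)$. Define $\Lambda$ by

$$\Lambda'=\sum_{k\in\mathbb Z}(\chi\circ\varphi^k)\,(\varphi^k)'.$$

The sum is locally finite and positive, and $(\Lambda\circ\varphi)'=\Lambda'$. So $\Lambda\circ\varphi-\Lambda$ is a nonzero constant, and $\Lambda$ maps $I$ onto $\mathbb R$. ∎

**Proof of Theorem 5:** Rescale $\Lambda$ so that $a_1$ is an integer. Put $a_2=0$ if $K=1$. By Dirichlet's approximation theorem, the set $\mathcal K=\{k\in\mathbb N:\operatorname{dist}(ka_2,\mathbb Z)\le1/k\}$ is infinite. Write $\theta(h)$ for the contrast applied to $h$.

*Step 1: frequencies that move $\theta$.* We have $\theta(H\circ\Lambda)=\int wH$, where $w$ is compactly supported and piecewise smooth. For distinct endpoints, $w$ has nonzero jumps $c_1,\dots,c_4$ at their images $y_1,\dots,y_4$. Integration by parts and the Riemann–Lebesgue lemma give

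$$2\pi k\Big|\int w(y)e^{2\pi iky}dy\Big|=|x_k|+o(1),\qquad x_k:=\sum_lc_le^{2\pi iky_l}.$$

Let $E$ be a compact set of vectors $(y_1,\dots,y_4)$ with distinct entries on which $x_k\to0$ along $\mathcal K$. Bounded convergence gives $\int_E|x_k|^2\to0$. The Riemann–Lebesgue lemma gives the limit $\int_E\sum_lc_l^2$. So $E$ is null. For almost all endpoints there are therefore $c>0$, integers $k_1<k_2<\cdots$ in $\mathcal K$ and phases $\beta_m$ such that

$$\int w(y)\,k_m\cos(2\pi k_my+\beta_m)\,dy\ge c\qquad\text{for all }m.$$

*Step 2: these frequencies are almost invisible.* On the event $q_0(U)\in I$, the variable $X=\Lambda(q_0(U))$ has a density, whose Fourier transform vanishes at infinity. Thin the sequence so that this transform has modulus at most $2^{-m}$ at $2\pi(k_m\pm k_l)$ for $l<m$. Put

$$H_N(y)=\sum_{m\le N}k_m\cos(2\pi k_my+\beta_m).$$

Then $H_N(y+a_1)=H_N(y)$. The difference $H_N(y+a_2)-H_N(y)$ is a sum of $N$ cosines with frequencies $2\pi k_m$ and amplitudes $2k_m|\sin(\pi k_ma_2)|\le2\pi$. Its second moment at $X$ is therefore at most $CN$.

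Multiply $H_N$ by a smooth cutoff that equals one on a sufficiently long interval, compose with $\Lambda$, and extend by zero. By bounded convergence, this gives a smooth $h$, compactly supported in $I$, with

$$\theta(h)\ge cN,\qquad\max_z\mathbb E\big[\{h(q_z(U))-h(q_0(U))\}^2\big]\le CN.$$

*Step 3: two laws.* Let all $U_z$ equal $U$, and let the arms be equally likely. Let $\xi$ be independent of $(U,Z)$. Take its density to be positive exactly on $(-1,1)$, with a smooth square root. Define $P_\delta$ by

$$Y_t=\delta\{h(t)-h(q_0(U))\}+\xi.$$

For both means and quantiles, $g=\delta h+\text{constant}$, and N1 holds with $r(t,y)=y-g(t)$. For fixed $h$, the bounds in N2 converge as $\delta\to0$ to their values at $\delta=0$. So $P_\delta\in\mathcal P$ for small $\delta$, with a choice of $\bar L$ that does not depend on $N$.

Given $(T,Z)$, the law of $Y$ is that of $\xi$ shifted by $\delta\{h(q_Z(U))-h(q_0(U))\}$. The squared Hellinger distance between $P_\delta$ and $P_0$ is thus at most $C\delta^2N$. Take $\delta=n^{-1/2}N^{-3/4}$. The two sample laws are within $CN^{-1/4}$ in total variation, while their values of $\sqrt n\,\theta$ differ by at least $cN^{1/4}$. Once $cN^{1/4}>2A$, the event in the theorem has probability at least $(1-CN^{-1/4})/2$ under one of the two laws. Let $n\to\infty$, and then $N\to\infty$. ∎

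**Proof of Theorem 6:** (a) By the calculation in the proof of Proposition 1, the maps commute exactly when the three location-scale pairs are collinear. If they are not collinear, Proposition 1(a) applies after relabeling. If they are collinear, then either both maps are translations, or they have a common fixed point $t^*$. Take $\Lambda(t)=t$ in the first case, and $\Lambda(t)=\log(t-t^*)$ on $(t^*,\infty)$ in the second.

(b) Every chain is analytic on $[0,1]$ and fixes both endpoints. At each endpoint some matching map has derivative different from one. So Assumption 4(i) holds at the endpoints with $V_0=[0,1]$, and some chain $\varphi$ has $\varphi'(0)=\mu<1$. No point of $(0,1)$ is fixed by all chains, since the three CDFs would agree there.

Suppose the two maps do not commute. Their commutator is not the identity, so it has the form $k(t)=t+ct^{p+1}+O(t^{p+2})$ with $c\ne0$ and $p\ge1$. In the coordinate $y=t^{-p}$,

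$$k(y)-y\to-pc,\qquad k'(y)=1+O(y^{-1-1/p}),\qquad\varphi'(y)\to\mu^{-p}>1.$$

The infimum of the images of a point $t\in(0,1)$ is fixed by every chain, so it equals $0$. Lemma S.1 now gives Assumption 4.

Suppose the two maps commute, so that all chains commute. If $\varphi$ had a fixed point in $(0,1)$, the smallest one would be fixed by every chain, because chains are increasing and permute the fixed points of $\varphi$. So $\varphi^m(t)\to0$ for all $t<1$. By Koenigs' linearization theorem, $\chi=\lim_m\mu^{-m}\varphi^m$ exists and is analytic near $0$, with $\chi'(0)=1$. The relation $\chi\circ\varphi=\mu\chi$ extends it to an analytic diffeomorphism of $(0,1)$ onto $(0,\infty)$. For every chain $\gamma$,

$$\chi(\gamma(t))=\lim_m\mu^{-m}\gamma(\varphi^m(t))=\gamma'(0)\chi(t).$$

So the first stage is a transformation model on $(0,1)$, with $\Lambda=\log\chi$. ∎
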